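\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=0.92in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2em,itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
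\newcommand{\Fphi}{\mathbf F_{\Phi}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}

\title{Embeddedness and Multiplicity of Surfaces\\ with Prescribed Anisotropic Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth even elliptic integrand on a closed Riemannian
three-manifold. Jiao and Zou showed that a generic function $h$ is the
anisotropic mean curvature of one closed almost embedded surface. We prove
that a generic $h$ is the anisotropic mean curvature of an embedded surface,
and also of infinitely many closed immersed surfaces whose
self-intersections lie arbitrarily close to the zero set of $h$. There is no
condition on the sign or size of $h$, and when $h$ has no zeros these
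surfaces are embedded. For an open and dense set of integrands, the last
statement holds for every nowhere vanishing $h$.

The surfaces are doublings of an anisotropic minimal surface. The number,
positions, sizes and orientations of their necks are selected by a max--min
procedure.
\end{abstract}

\section{Introduction}

Fix a closed connected Riemannian manifold $(M^3,g)$ and a smooth even
elliptic integrand $\Phi$ on its unit tangent bundle. For
$h\in C^\infty(M)$, the smooth critical points of
\[
\mathcal A_{\Phi,h}(\Omega)=\Fphi(\partial\Omega)-\int_\Omega h\dd V_g,
\qquad \Fphi(S)=\int_S\Phi(x,\nu)\dd\cH^2_g,
\]
have boundaries of anisotropic mean curvature $H_\Phi=h$. An immersed
surface with a global unit normal for which this equation holds is called an
\emph{$h$-APMC surface}.

For the area integrand, Zhou and Zhu \cite{ZZ19,ZZ20} found closed almost
embedded solutions for constant and for generic $h$, and Bellettini and
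Wickramasekera \cite{BWi20} treated nonnegative $h$. Anisotropic min--max
theory for constant $h$ is due to De Philippis and De Rosa \cite{DD24} and
to De Philippis, De Rosa and Li \cite{DDL24}. Jiao and Zou \cite{JZ26a} then
proved that, for every $\Phi$, each $h$ in an open and dense class, the
\emph{$\Phi$-good} functions, admits a closed almost embedded $h$-APMC
boundary.

This leaves two questions. The first is whether self-touching can be
avoided. Bellettini and Workman \cite{BWo22} showed that it can for constant
mean curvature in positive Ricci curvature. It can also be avoided by
perturbing the metric \cite{Whi19} or the integrand
\cite[Appendix~B]{JZ26b}. The second question is how many solutions there
are. For the area integrand, Gaspar and Marx-Kuo \cite{GM25} conjectured
that every $h$ admits infinitely many. The difficulty is that
$\mathcal A_{\Phi,h}$ is not invariant under taking complements, and this is
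the symmetry behind the existence of infinitely many minimal surfaces. Dey
\cite{Dey23} obtained a large finite number of solutions when $h$ is a small
constant. In \cite{GM25}, infinitely many are obtained for a class of
functions of small $L^1$ norm which vanish, together with their normal
derivative, on a strictly stable minimal hypersurface.

We address both questions under the hypotheses of \cite{JZ26a}.

\begin{samepage}
\begin{theorem}[Embeddedness and multiplicity]\label{thm:main}
Let $\Phi$ be a smooth even elliptic integrand on $(M^3,g)$.
\begin{enumerate}[label=(\roman*)]
\item For every $h$ in an open and dense subset of $C^\infty(M)$, there is a
nonempty smooth closed \emph{embedded} surface $\partial\Omega$ with
$H_\Phi=h$ for the outward normal of $\Omega$.
\item For every $h$ in a residual subset of $C^\infty(M)$, there are closed
connected immersed $h$-APMC surfaces $S_1,S_2,\dots$ with pairwise distinct
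images, bounded area and $\chi(S_n)\to-\infty$. Any given neighborhood of
$h^{-1}(0)$ contains all self-intersections of $S_n$ for large $n$. If $h$
has no zeros, the $S_n$ are embedded boundaries as in \textup{(i)}.
\end{enumerate}
\end{theorem}
\end{samepage}

In the presence of a nondegenerate minimal surface, the residual set can be
replaced by an explicit one.

\begin{theorem}[Nondegenerate case]\label{thm:nondeg}
Let $\Sigma$ be a closed connected embedded nondegenerate $\Phi$-minimal
surface. Then the conclusion of Theorem~\ref{thm:main}\textup{(ii)} holds
for every $h\in C^\infty(M)$ with $\cH^2_g(\Sigma\cap h^{-1}(0))=0$, and
$S_n\to2\Sigma$ as varifolds. This includes every $\Phi$-good function and
every nowhere vanishing function. Such a $\Sigma$ exists for an open and
dense set of integrands and, when $\Phi\equiv1$, for an open and dense set
of metrics.
\end{theorem}

Taking $\Phi\equiv1$ in Theorem~\ref{thm:main}(ii) proves the conjecture of
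\cite{GM25} in dimension three, in the class of immersed surfaces, for every
metric and generic $h$. We do not prove the strongest conceivable statement,
that every $h$ admits infinitely many embedded solutions. Our surfaces do
cross themselves when $h$ changes sign on the doubled surface, and we
perturb $h$ when that surface is degenerate.

Part (i) follows from \cite{JZ26a} by a transversality argument in the
manner of White \cite{Whi91,Whi19}. The main work is in (ii), where we join
two oppositely oriented copies of a $\Phi$-minimal surface by many
anisotropic catenoids. For the area integrand, doublings of constant mean
curvature were constructed in symmetric settings by Ritor\'e \cite{Rit97}
and by Butscher and Pacard \cite{BP06}, and for small mean curvature by
Mazurowski \cite{Maz20}. Minimal doublings were developed by Kapouleas and
his collaborators; see \cite{KM20}. Closest to our approach is the work of
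Chu and Stern \cite{CS25}, who place the necks of a minimal doubling by
minimizing a Coulomb-type energy.

We truncate the functional so that it is uniformly convex once the position
and signed size of each neck are fixed. We minimize it, subtract a fixed
cost per neck, and maximize over all configurations of necks. Max--min
schemes of this kind are known for semilinear equations \cite{CPS13}.
Inserting, deleting or resizing a single neck shows that the truncation is
inactive at a maximum. The necks orient themselves according to the sign of
$h$. To leading order they replace $\Phi$ by
$\Phi-\eps|h|(\det A_\Phi)^{-1/4}$, where $A_\Phi$ is the vertical Hessian
of $\Phi$ and $\eps$ measures the distance between the sheets. After
smoothing, this is again an even elliptic integrand. We handle degenerate
surfaces by applying anisotropic min--max theory to it, and this is
how the degenerate case is treated even when $\Phi\equiv1$.

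Section~\ref{sec:prelim} collects the results we quote and the local models.
Section~\ref{sec:generic} contains the transversality argument and the
choice of the surface to be doubled. Section~\ref{sec:doubling} carries out
the construction and ends with the proofs of both theorems. The catenoid is
constructed in Appendix~\ref{app:catenoid}.

\section{Geometric and variational preliminaries}\label{sec:prelim}

\subsection{Terminology and known results}

We extend $\Phi$ one-homogeneously, and write $A_\Phi(x,\nu)>0$ for its
vertical Hessian restricted to $\nu^\perp$. A point of an immersed surface
is \emph{simple} if no other point has the same image. An immersion is
\emph{almost embedded} if, near each self-intersection, its sheets lie on
one side of each other. A solution is \emph{nondegenerate} if its Jacobi
operator has trivial kernel. A Morse function $h$ is \emph{$\Phi$-good} if
$0$ is a regular value both of $h$ and of the anisotropic mean curvature of
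$h^{-1}(0)$.

We fix a smooth nonincreasing function $\vartheta$ equal to $1$ on $[0,1]$
and to $0$ on $[2,\infty)$, and put $T_a(t)=t\,\vartheta(|t|/a)$. Standard
elliptic estimates \cite{GT01} are used without comment.

\begin{theorem}[{\cite[Theorem~1.1, Proposition~3.3, Corollary~3.6]{JZ26a}}]
\label{thm:JZa}
The $\Phi$-good functions form an open and dense subset of $C^\infty(M)$.
Each of them admits a nonempty smooth closed almost embedded $h$-APMC
boundary whose touching set is $\cH^2_g$-null.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{JZ26b}}]\label{thm:JZb}
There is a nonempty closed embedded $\Phi$-minimal surface $\Gamma$ of Morse
index at most one. It satisfies $\cH^2_g(\Gamma\cap B_r(x))\le Cr^2$ for all
$x$ and $r$, where $C$ depends only on $(M,g)$ and on the ellipticity and
$C^3$ bounds of $\Phi$.
\end{theorem}

The last assertion comes from the construction in \cite{JZ26b}. There
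$\Gamma$ is the support of a varifold limit of min--max surfaces obeying the
uniform mass-ratio bound of \cite{DDL24,JZ26a}; see Theorems~2.13
and~3.5(iii) and Section~4 of \cite{JZ26b}.

\begin{theorem}[{\cite[Theorem~3]{Whi87}}]\label{thm:white}
Let $\Phi_j\to\Phi$ smoothly, and let $\Gamma_j$ be closed embedded
$\Phi_j$-minimal surfaces of bounded area and genus. Then a subsequence
converges to a smooth closed embedded $\Phi$-minimal surface, smoothly and
with finite multiplicity outside a finite set.
\end{theorem}

\subsection{Adapted coordinates}

\begin{lemma}\label{lem:coords}
Near a closed embedded surface $\Sigma$ there are tubular coordinates
$(x,z)$ and a metric $\gamma$ on $\Sigma$, depending smoothly on $\Sigma$,
in which the graph of $u$ has energy
$\int_\Sigma F(x,u,\nabla u)\dd A_\gamma$ with
\begin{equation}\label{eq:normalform}
F(x,0,p)=1+\tfrac12|p|^2+O(|p|^3).
\end{equation}
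If $\dd V_g=\mathcal J\dd z\dd A_\gamma$ and $\psi=f\,(\det A_\Phi)^{-1/4}$
with $f\in C^\infty(M)$, then
\begin{equation}\label{eq:psi}
\mathbf F_\psi(\operatorname{graph}u)=\int_\Sigma(f\mathcal J)(x,u)\,
\bigl(\det F_{pp}(x,u,\nabla u)\bigr)^{-1/4}\dd A_\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Use the coordinates
$(x,z)\mapsto\exp_x\bigl(z\,\Phi^{-1}(\det A_\Phi)^{-1/4}D_v\Phi\bigr)$,
with all terms evaluated at $(x,\nu(x))$. Then
\[
F(x,0,p)\dd A_\gamma=\Phi\bigl(x,\nu-(\det A_\Phi)^{-1/4}\hat p\bigr)\dd A_g,
\]
where $\hat p$ is the covector extending $p$ and annihilating $D_v\Phi$. The
linear term in $p$ vanishes, and the Hessian is
$(\det A_\Phi)^{-1/2}A_\Phi\dd A_g$. So \eqref{eq:normalform} holds for the
metric $\gamma$ conformal to $A_\Phi^{-1}$ with
$\dd A_\gamma=\Phi\dd A_g$.

In general $F=\mathcal J\,\Phi(n)$ with $n=\mathrm dz-p$. The Hessian of
$\Phi$ at $n$ is $|n|^{-1}A_\Phi$. A $\gamma$-orthonormal coframe projects
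to a parallelogram of area $(\mathcal J|n|)^{-1}$ in $n^\perp$. Hence
$\det F_{pp}=|n|^{-4}\det A_\Phi$. As the area element of the graph is
$\mathcal J|n|\dd A_\gamma$, we get \eqref{eq:psi}.
\end{proof}

We will consider pairs of graphs $u_\pm=m\pm w$, with the upward normal on
$u_+$ and the downward normal on $u_-$. If $\Sigma$ is one-sided, then $z$
and $m$ take values in the flat normal line bundle, while $w$ is a function.
All constructions below are invariant under
$(u_+,u_-)\mapsto(-u_-,-u_+)$, so they cover this case as well.

\subsection{The anisotropic catenoid}\label{subsec:catenoid}

Freezing $\Phi$ at $x\in\Sigma$ gives a constant even elliptic integrand on
$T_x\Sigma\times\R$, whose points we denote by $(y,z)$. The next two
propositions are proved in Appendix~\ref{app:catenoid}.

\begin{proposition}\label{prop:catenoid}
There is a properly embedded annulus $\cC=-\cC$, minimal for the frozen
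integrand and depending smoothly on $x$, whose ends are the graphs
$z=\pm(\log|y|+\mathrm{const})+O(|y|^{-1/2})$. This expansion may be
differentiated.
\end{proposition}

Let the normal $\nu$ of $\cC$ point upward on the upper end. Fix $K>1$. For
$K^{-1}\le|\theta|\le K$, give $\theta\cC$ the normal $\nu(q)$ at
$\theta q$. Its ends are graphs $c_\pm(y)=\pm\theta\log|y|+O(1)$, and the
normal points upward on $c_+$. Thus changing the sign of $\theta$ exchanges
the two sheets. Take $R_0$ so large that the ends are graphical over
$|y|\ge R_0/2$, and set
\[
\mathbf n=\vartheta(2|y|/R_0)\,\nu\pm\bigl(1-\vartheta(2|y|/R_0)\bigr)\partial_z,
\qquad \pair v{v'}=\int_{\theta\cC}\vartheta(|y|/R_0)\,vv' .
\]
The \emph{graph} of a function $v$ on $\theta\cC$ is
$\{q+v(q)\mathbf n(q)\}$, and $G(q,v,\nabla v)$ denotes its frozen energy
density. For $|y|\ge R_0$ this density does not depend on $v$ and is
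strictly convex in $\nabla v$. Let $Q_r$ be the second variation at $v=0$ of
the integral of $G$ over $\cC_r=\theta\cC\cap\{|y|\le r\}$. The form
$Q=Q_\infty$ is defined on
$\dot H=\{v\in H^1_{\rm loc}:\nabla v\in L^2\}$, with squared norm
$\pair vv+\|\nabla v\|_{L^2}^2$.

\begin{proposition}\label{prop:spectrum}
Compactly supported functions are dense in $\dot H$. The kernel of $Q$
consists of the translation fields. There is $v_0>0$ with
$\pair{v_0}{v_0}=1$ and $Q(v_0,\cdot)=-\lambda_0\pair{v_0}\cdot$, where
$\lambda_0>0$. Let $\cZ=\ker Q\oplus\R v_0$. For large $R$ there is $c>0$,
independent of $x$ and $\theta$, such that
\begin{equation}\label{eq:neckcoercive}
Q_R(v)\ge c\|v\|_{H^1(\cC_R)}^2\qquad\text{whenever }\pair v\cZ=0 .
\end{equation}
The dilation field $v_*$, generated by varying $\theta$, satisfies
$\pair{v_*}{v_0}\ne0$.
\end{proposition}

\section{Generic prescription functions and base surfaces}\label{sec:generic}

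\subsection{Generic absence of touching}

\begin{proposition}\label{prop:generic}
For $h$ in a residual subset of $C^\infty(M)$, every closed almost embedded
$h$-APMC surface whose simple points are dense is nondegenerate and
embedded.
\end{proposition}

\begin{proof}
Consider pairs $(h,\iota)$, where $\iota:S\to M$ is a closed $h$-APMC
immersion whose simple points are dense. They form a second countable space,
so it suffices to work near one pair and to write the immersions as normal
graphs of $u\in C^{2,1/2}(S)$. The simple points form an open set, and a
function orthogonal to $f\circ\iota$ for all $f\in C^\infty(M)$ vanishes on
that set.

In particular, there is a finite-dimensional space
$\mathcal Y\subset C^\infty(M)$ whose pullback complements the range of the
Jacobi operator. For $h'$ near $h$, the map
$(u,f)\mapsto H_\Phi[u]-(h'+f)$ is then a submersion on a fixed small ball
in $C^{2,1/2}(S)\times\mathcal Y$. Its zero set is a manifold of dimension
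$\dim\mathcal Y$. By Sard's theorem there are arbitrarily small $f$ for
which all solutions in the ball are nondegenerate. The functions $h'$ with a
degenerate solution in a smaller closed ball form a closed set, by elliptic
regularity. This set is therefore nowhere dense.

Near a nondegenerate pair, the solutions form a smooth branch
$h\mapsto\iota_h$. Let $\mathcal O$ be the open set of those $h$ for which
two sheets of $\iota_h$ are graphs over a common disk with a difference that
changes sign. Such an immersion is not almost embedded if its simple points
are dense.

Suppose that $\iota_h$ is almost embedded with dense simple points, and that
$\iota_h(q_1)=\iota_h(q_2)$ with $q_1\ne q_2$. The gap between the two
sheets is nonnegative and somewhere positive. Under $h\mapsto h+tf$, its
value at the touching point has derivative
\[
\int_S\bigl(\pm\mathcal G(q_1,\cdot)\pm\mathcal G(q_2,\cdot)\bigr)\,f\circ\iota_h,
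\]
where $\mathcal G$ is the Green function of the Jacobi operator. The first
factor is unbounded near $q_1$, so some $f$ makes the integral negative.
Then $h+tf\in\mathcal O$ for small $t>0$. Thus $h$ lies in the nowhere dense
set $\partial\mathcal O$.
\end{proof}

\subsection{The surface to be doubled}

\begin{lemma}\label{lem:null}
If $h$ is $\Phi$-good and $\Sigma$ is $\Phi$-minimal, then
$\cH^2_g(\Sigma\cap h^{-1}(0))=0$.
\end{lemma}

\begin{proof}
At a density point of the intersection, the two surfaces would agree to
infinite order. The anisotropic mean curvature of $h^{-1}(0)$ and its
differential would both vanish there.
\end{proof}

\begin{lemma}\label{lem:base}
Let $\Phi_j\to\Phi$ smoothly. Along a subsequence, there are closed
connected embedded $\Phi_j$-minimal surfaces converging smoothly, with
multiplicity one, to a closed embedded $\Phi$-minimal surface of area at
most $C(M,g,\Phi)$.
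\end{lemma}

\begin{proof}
Let $\Gamma_j$ be a component of the surface given by
Theorem~\ref{thm:JZb} for $\Phi_j$. It is two-sided in balls of a fixed
small radius $r_0$. Where it is stable and two-sided, we have
$\int|A|^2\zeta^2\le C\int(|\nabla\zeta|^2+\zeta^2)$; see
\cite[(2.8)]{JZ26a}. Choose $r_j\le r_0$ so that $\Gamma_j$ is stable in all
balls of radius $r_j$, and either $r_j=r_0$ or it is unstable in some ball
of radius $2r_j$. In the latter case it is stable outside that ball. Cutoffs
at the scales $r_j$ and $r_0$ have bounded Dirichlet integral, by the
mass-ratio bound. Hence $\int_{\Gamma_j}|A|^2\le C$, and the genus is
bounded by the Gauss--Bonnet theorem.

Let $\Sigma$ be the limit given by Theorem~\ref{thm:white}. By the maximum
principle $\Gamma_j$ cannot shrink to a point. Since it is connected, it
converges to $\Sigma$ in Hausdorff distance, and $\Sigma$ is connected.

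Suppose the multiplicity is one. A small cylinder about an exceptional point
is foliated by $\Phi_j$-minimal graphs, one of which has the same boundary
curve as $\Gamma_j$ \cite[Appendix]{Whi87}. By the maximum principle
$\Gamma_j$ coincides with that leaf, so the convergence is smooth.

Otherwise, the normalized distance between the outermost sheets converges to
a positive Jacobi field on the two-sided cover of $\Sigma$ minus finitely
many points. Points have zero capacity, so this cover is stable. If $\Sigma$
is nondegenerate, the implicit function theorem gives the required surfaces.
If it is degenerate, a Jacobi field lifts to a first eigenfunction of the
cover. Then $\Sigma$ is two-sided and its kernel is spanned by a positive
function. The implicit function theorem now gives smoothly converging
foliations of a fixed neighborhood of $\Sigma$, with $H_{\Phi_j}$ constant
on each leaf. On the highest and the lowest leaf meeting $\Gamma_j$, these
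constants have weakly opposite signs by the maximum principle. Some leaf
between them is $\Phi_j$-minimal, and these leaves converge smoothly to
$\Sigma$.
\end{proof}

\section{Prescribed anisotropic doubling in dimension three}\label{sec:doubling}

Given $h\in C^\infty(M)$, set
$\psi_j=(h^2+j^{-2})^{1/2}(\det A_\Phi)^{-1/4}$, and choose
$\eps_j\downarrow0$ so fast that $\eps_j\psi_j\to0$ smoothly.

\begin{theorem}[Doubling]\label{thm:doubling}
Suppose that, along a sequence $j\to\infty$, closed connected embedded
$(\Phi-\eps_j\psi_j)$-minimal surfaces $\Sigma_j$ converge smoothly with
multiplicity one to $\Sigma_\infty$, and that $h\ne0$ almost everywhere on
$\Sigma_\infty$. Then for large $j$ there are functions $h_j\to h$ in
$C^\infty(M)$ and closed connected immersed $h_j$-APMC surfaces $S_j$ such
that:
\begin{enumerate}[label=(\roman*)]
\item $S_j\to2\Sigma_\infty$ as varifolds, $\chi(S_j)\to-\infty$ and
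$\max|A_{S_j}|\to\infty$;
\item for each $c>0$ and large $j$, $S_j$ has no self-intersection in
$\{|h|\ge c\}$, and if $h$ has no zero on $\Sigma_\infty$ then $S_j$ is an
embedded boundary with its outward normal;
\item $h_j=h$ if $\Sigma_\infty$ is nondegenerate.
\end{enumerate}
\end{theorem}

We drop the index $j$, write $\Sigma=\Sigma_j$, and use the coordinates and
metric of Lemma~\ref{lem:coords}. After identifying $\Sigma$ with
$\Sigma_\infty$, all coefficients converge smoothly. The symbol $o(1)$
refers to $j\to\infty$. Constants $c,C$ are independent of $j$ and of the
configuration of necks. We reserve $C_0$ for \emph{absolute} constants,
which may change from line to line.

Write $h\dd V_g=k\dd z\dd A_\gamma$ with $k=k_0+k_1z+O(z^2)$, and put
$\cK=\int_0^zk$. The second-order Taylor polynomial $F_2$ of $F$ in $(z,p)$
satisfies
\[
\int F_2(x,u,\nabla u)=|\Sigma|+\int\bigl(H_0u+\tfrac12uJu\bigr),
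\qquad J=-\Delta-V,
\]
and $J$ converges to the Jacobi operator $J_\infty$ of $\Sigma_\infty$.
Since $\Sigma$ is critical for $\Phi-\eps\psi_j$, formula \eqref{eq:psi}
gives $|H_0|\le C\eps$. With dominated convergence it also gives, for smooth
$\zeta$,
\begin{equation}\label{eq:H0}
\int H_0\zeta=\eps\int\Bigl(\sgn(k_0)k_1\zeta-\tfrac14|k_0|\tr P_\zeta\Bigr)+o(\eps),
\qquad P_\zeta=(F_{ppz}\zeta+F_{ppp}\nabla\zeta)\big|_{z=p=0}.
\end{equation}

\subsection{The truncated functional}

Define the neck scale $\tau\to0$ by $\eps=\tau L$, where
$L=\frac12\log(1/\tau)$, and put
\[
\delta'=\tau e^{L^{1/4}},\qquad\delta=\tau e^{\sqrt L},\qquad
\rho=\sqrt\tau,\qquad\ell=\rho L^2,\qquad\mu=2\pi\tau^2L .
\]
Note that $\delta/\tau$ exceeds every power of $L$. Fix a maximal
$\ell$-separated subset of $\{|k_0|\ge1/L\}$. The closed balls of radius
$\ell$ about its points are called \emph{anchor balls}.

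\begin{definition}\label{def:admissible}
A configuration $\{(x_i,\theta_i)\}_{i=1}^N\subset\Sigma\times\R$ is
\emph{admissible} if $N\le L/\tau$, $K^{-1}\le|\theta_i|\le K$,
$\dist(x_i,x_l)\ge\delta$ for $i\ne l$, and every anchor ball contains some
$x_i$.
\end{definition}

Let $E$ be the span of the eigenfunctions of $J_\infty$ with nonpositive
eigenvalue, and let $E_0=\ker J_\infty$. Denote the $L^2$ projections onto
them by $\Pi$ and $\Pi_0$. Fix $\Lambda>0$ with $J_\infty+\Lambda\Pi>0$, and
a bump function $\varrho\ge0$ supported in a ball of $\Sigma_\infty$ on
which $h\ne0$. For $\eta\in E_0$ define $h_\eta$ by
\[
h_\eta\dd V_g=(k+z\varrho\eta)\dd z\dd A_\gamma
\]
near $\Sigma$, and cut off the difference $h_\eta-h$ at a fixed distance.
For a co-oriented immersed surface $S$ near $\Sigma$, let
$\mathcal A_\eta(S)$ be $\Fphi(S)$ minus the oriented integral of
$(\cK+\frac12z^2\varrho\eta)\dd A_\gamma$ over $S$. The critical points of
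$\mathcal A_\eta$ are the $h_\eta$-APMC surfaces.

We use five constants, chosen in this order: a large absolute constant $K$,
a large $R>4R_0$, and small numbers $\sigma$, $\kappa$, $\sigma_1$. For an
admissible configuration, let
\[
d_i=\dist(\cdot,x_i),\qquad
d=\min\bigl\{\rho,\max\{R\tau,\min\nolimits_id_i\}\bigr\},\qquad
s=\frac\tau d\log^3\frac d\tau .
\]
Also let $D_i=B_{2R\tau}(x_i)$, $\Sigma^*=\Sigma\setminus\bigcup_iD_i$ and
$\omega=\sum_i\vartheta(d_i/R\tau)$.

Let $\mathcal X$ be the convex set of tuples $U=(u_\pm,(t_i,v_i)_i,\eta)$
with the following properties. The functions $u_\pm=m\pm w$ lie in
$H^1(\Sigma)$, the $t_i$ are real, and $\eta\in E_0$ has $\|\eta\|\le1$. The
function $v_i$ lies in $H^1(\cC_{2R})$, for the model $\theta_i\cC$ at
$x_i$, and $\pair{v_i}\cZ=0$. Finally,
\begin{equation}\label{eq:match}
u_\pm(\exp_{x_i}\tau y)=t_i+\tau\bigl(1-\vartheta(2|y|/R)\bigr)(c_\pm\pm v_i)
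\qquad(|y|\le2R),
\end{equation}
where $v_i$ is evaluated on the corresponding end. We use \eqref{eq:match}
to extend $v_i$ beyond $|y|=2R$. Observe that $w=0$ and $m=t_i$ on
$B_{R\tau/2}(x_i)$.

When the $v_i$ are small, $U$ describes a closed surface $S$. It consists of
the graphs of $u_\pm$ outside the balls $B_{R\tau}(x_i)$ and of the necks
\[
\{(\exp_{x_i}\tau y,\;t_i+\tau z):(y,z)\in\operatorname{graph}v_i\}.
\]
On the $i$-th neck, $\mathcal A_\eta$ has density
$\tau^2G_i(q,v_i,\nabla v_i,t_i,\eta)$. Here $G_i$ has bounded derivatives,
$G_i-G=O(\tau+|t_i|)$ together with its derivatives in $(q,v,\nabla v)$, and
$\eta$ occurs multiplied by the square of the height.

Let $G_2$ and $\cK_2$ be the second-order Taylor polynomials of $G$ in
$(v,\nabla v)$ and of $\cK$ in $z$. Set
\begin{gather*}
\widetilde F=F_2+\vartheta\bigl(|(z,p)|/s\bigr)(F-F_2),\qquad
\widetilde\cK=\cK_2+\vartheta(|z|/s)(\cK-\cK_2),\\
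\widetilde G_i=G_2+\vartheta\bigl(|(v,\nabla v)|/\sigma\bigr)
\bigl(G_i(q,v,\nabla v,T_{\tau^{2/3}}(t),\eta)-G_2\bigr).
\end{gather*}
With $C_1$ independent of $R$, we have
\begin{equation}\label{eq:remainder}
|D^n_{z,p}(\widetilde F-F_2)|+|\partial_z^n(\widetilde\cK-\cK_2)|\le C_1s^{3-n}
\qquad(0\le n\le3).
\end{equation}
We take $R$ so large that \eqref{eq:neckcoercive} holds,
$C_1s\le\frac12$, and $|\nabla c_\pm|\le\frac12|y|^{-1}\log^3|y|$ for
$|y|\ge R$.

One more term will force the size of a neck to match the flux through it.
Let $[f]_x$ be the mean of $f$ over $B_\tau(x)$, and let $\mathsf p_i$ be
the uniform probability density on $B_\tau(x_i)$. Let $\mathsf p_i'$ be a
smooth radial probability density of fixed profile supported in
$\{\delta'<d_i<2\delta'\}$. Put
\[
\hat a_i=L^{-1/4}\int w\,\mathsf p_i',\qquad
\cB_i=\tau^2L^{1/8}\Bigl(1-\vartheta\bigl(|\theta_i-\hat a_i/\tau|/\sigma_1\bigr)\Bigr).
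\]
For a parameter $\xi\in E$ with $\|\xi\|\le\eps$, define
\begin{align}
\cF(U)={}&\sum_\pm\int_\Sigma(1-\omega)\bigl(\widetilde F(x,u_\pm,\nabla u_\pm)
\mp\widetilde\cK(x,u_\pm)\bigr)
+\tau^2\sum_i\int_{\cC_{2R}}\vartheta(|y|/R)\,\widetilde G_i\notag\\
&-2\int_\Sigma(1-\omega)\varrho\eta\,T_{\tau^{2/3}}(m)\,T_{K\eps}(w)\notag\\
&+\kappa^{-1}\eps^2\|\eta\|^2+\Lambda\|\Pi((1-\omega)m)-\xi\|^2-\sum_i\cB_i .
\label{eq:functional}
\end{align}
We say that \emph{the truncation is inactive} if
\begin{equation}\label{eq:inactive}
\begin{gathered}
|(u_\pm,\nabla u_\pm)|<s\ \text{ on }\spt(1-\omega),\qquad
|(v_i,\nabla v_i)|<\sigma\ \text{ on }\cC_{2R},\\
|m|<\tau^{2/3},\qquad|w|<K\eps .
\end{gathered}
\end{equation}
In that case the first two lines of \eqref{eq:functional} add up to
$\mathcal A_\eta(S)$.

Differences of elements of $\mathcal X$ are written
$\varphi=(\alpha,\beta,(\dot t_i,\dot v_i)_i,\dot\eta)$, where $\alpha$ and
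$\beta$ are the changes of $m$ and $w$. We set
\[
\|\varphi\|^2=\|\alpha\|_{H^1}^2+\|\beta\|_{H^1}^2
+\tau^2\sum_i\|\dot v_i\|^2_{H^1(\cC_{2R})}+\eps^2\|\dot\eta\|^2 .
\]

\begin{lemma}[Convexity]\label{lem:convex}
If $\sigma$ and $\kappa$ are small, then for $U,U+\varphi\in\mathcal X$ the
quantity $\cD=\cF(U+\varphi)-\cF(U)-\mathrm d\cF(U)\varphi$ satisfies
\begin{equation}\label{eq:convex}
\cD\ge c\|\varphi\|^2,\qquad
(1+o(1))\,\cD\ge\int_{\Sigma^*}(1-C_1s)|\nabla\beta|^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:point}
[\beta]_x^2\le C_0L\,\cD\qquad\text{whenever }d(x)\ge\delta .
\end{equation}
\end{lemma}

\begin{proof}
The mean of an $H^1$ function over a ball of radius $\tau$ is at most
$C\sqrt L$ times its norm. Hence $|\dot t_i|\le C\sqrt L\|\varphi\|$. Since
$\beta$ vanishes on each $B_\tau(x_i)$, the same inequality on the enlarged
anchor balls gives
$\|\beta\|_{L^2(\{|k_0|\ge1/L\})}\le\rho L^3\|\varphi\|$. The complement of
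this set has measure $o(1)$, so $\|\beta\|_{L^2}=o(1)\|\varphi\|$.

We estimate the Hessian of $\cF$ at an arbitrary point. The neck terms
involving $\dot t_i$ or $\dot\eta$ are bounded by
\[
C\sum_i\Bigl(\tau^{4/3}\dot t_i^2+\tau^2|\dot t_i|\|\dot v_i\|_{H^1}
+\tau^{8/3}\|\dot\eta\|\bigl(|\dot t_i|+\|\dot v_i\|_{H^1}\bigr)\Bigr)
=o(1)\|\varphi\|^2,
\]
because $N\le L/\tau$. The second line of \eqref{eq:functional} contributes
at most $C\eps\|\dot\eta\|\|\alpha\|_{L^2}+o(1)\|\varphi\|^2$. Since
$(\int\beta\mathsf p_i')^2\le CL^{1/4}\int_{B_{\delta/2}(x_i)}|\nabla\beta|^2$,
the terms $\cB_i$ contribute $o(1)\|\varphi\|^2$.

The Hessian of $\widetilde G_i$ in $(v,\nabla v)$ differs from that of $G_2$
by $O(\sigma)+o(1)$. On $R\le|y|\le2R$, both the neck density and the sheet
density are uniformly convex in the gradient. By \eqref{eq:neckcoercive},
the neck term and the gradient terms on $D_i$ therefore contribute at least
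$c\tau^2\|\dot v_i\|^2_{H^1(\cC_{2R})}$. By \eqref{eq:match}, this also
controls $\int_{D_i}(|\nabla\alpha|^2+|\nabla\beta|^2)$.

On $\Sigma^*$ we use \eqref{eq:remainder}. The gradient terms in half the
Hessian are at least $(1-C_1s)(|\nabla\alpha|^2+|\nabla\beta|^2)$, and the
lower-order terms containing $\beta$ are $o(1)\|\varphi\|^2$. Up to
$o(1)\|\varphi\|^2$, the terms in $\alpha$ give the quadratic form of
$J+\Lambda\Pi$, except that $|\nabla\alpha|^2$ carries a weight which is at
least $c$ and tends to $1$ in measure. By Rellich's theorem and lower
semicontinuity, this form is at least $c\|\alpha\|_{H^1}^2$ for large $j$.
For small $\kappa$ the term $\eps\|\dot\eta\|\|\alpha\|_{L^2}$ is absorbed.
This proves \eqref{eq:convex}.

Finally,
\[
|[\beta]_x|\le C_0\int\frac{|\nabla\beta|}{\tau+\dist(x,\cdot)}+C\|\beta\|_{H^1}.
\]
By \eqref{eq:convex}, the integral over $\Sigma^*$ is at most
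$C_0\sqrt{L\cD}$. The integral over the disks is at most
$C(\sum_i\tau^2d_i(x)^{-2})^{1/2}\|\varphi\|=o(1)\|\varphi\|$. This gives
\eqref{eq:point}.
\end{proof}

Thus $\cF$ has a unique minimizer in $\mathcal X$. We denote the minimum
value by $\cE$.

\subsection{Estimates for the minimizer}

Let $U$ be the minimizer for an arbitrary admissible configuration. It
solves uniformly elliptic equations in divergence form, so it is
continuously differentiable. Put
\begin{gather*}
W=\eps+\sup|w|,\qquad b=W/L,\qquad X=W+\sup|m|,\\
e=\tau\bigl(1+X+\max_i\|v_i\|_{H^1(\cC_{4R})}\bigr).
\end{gather*}
The Lagrange multipliers in the equation for $v_i$ are $O(e/\tau)$, and
interior estimates give $\|v_i\|_{C^1(\cC_{3R})}\le Ce/\tau$.

Any pair $\alpha,\beta\in H^1(\Sigma)$ defines a variation in $\mathcal X$
which changes $u_\pm$ by $\alpha\pm\beta$ outside the balls
$B_{R\tau}(x_i)$. Indeed, take
\begin{equation}\label{eq:lift}
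\dot t_i=[\alpha]_{x_i},\qquad
\tau\dot v_i=\bigl(1-\vartheta(2|y|/R)\bigr)\bigl(\beta\pm(\alpha-\dot t_i)\bigr).
\end{equation}
On $D_i$, the first variation of the neck term is a multiple of
$[\beta]_{x_i}$, plus a multiple of $[\alpha]_{x_i}$ of size $O(\tau^2)$,
plus a term that involves only $\nabla\alpha$ and $\nabla\beta$. We
therefore obtain equations on all of $\Sigma$:
\begin{align}
(J+\Lambda\Pi)m&=\dv Y_1+f_1+O(W+\rho X),\label{eq:m}\\
Jw&=k_0-2\pi\sum_i(a_i\mathsf p_i+a_i'\mathsf p_i')+\dv Y_2+f_2+O(X).\label{eq:w}
\end{align}
Here $|a_i|\le Ce$, and $a_i'=O(\tau L^{-1/8})$ comes from $\cB_i$. We call
$a_i$ the \emph{flux} of the $i$-th neck. By \eqref{eq:remainder},
\begin{equation}\label{eq:sources}
|Y_l|+|f_l|\le Cs^2\ \text{ on }\Sigma^*,\qquad
|Y_l|+|f_l|\le Ce/\tau\ \text{ on }D_i .
\end{equation}

\begin{lemma}[A priori estimates]\label{lem:apriori}
We have $e\le Cb$, $|a_i|\le C_0b$, and
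\begin{equation}\label{eq:Wmean}
W\le2\eps+2\sup\{|[w]_x|:d(x)\ge\delta\}.
\end{equation}
There are constants $m_i=t_i+O(e+W\tau/\delta)$ and $w_i=O(e+W\tau/\delta)$
such that, wherever $r=\max\{d_i,\tau\}\le\delta/4$,
\begin{equation}\label{eq:expansion}
|m-m_i|+\Bigl|w-w_i-a_i\log\frac r\tau-a_i'\log^+\frac r{\delta'}\Bigr|
\le C\Bigl(e\sqrt{\frac\tau r}+(W+e)\frac r\delta+|a_i'|\Bigr).
\end{equation}
The constants $C$ do not depend on $\kappa$ or $\sigma_1$.
\end{lemma}

\begin{proof}
About $\eta$ and $a_i'$ we use only that $\|\eta\|\le1$ and
$a_i'=o(\tau)$. This gives the last assertion.

\smallskip\noindent\textbf{Step 1: the function $m$.}
Let $\mathcal G$ be the Green function of $J+\Lambda\Pi$. Its first
derivatives are $O(\dist^{-1})$ and its mixed second derivatives are
$O(\dist^{-2})$. By \eqref{eq:sources},
\[
|Y_1|+|f_1|\le L^C\Bigl(\tau+\sum_ie\tau(\tau+d_i)^{-2}\mathbf 1_{\{d_i<\rho\}}\Bigr).
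\]
Integrating each term against $\mathcal G$ and absorbing the term $\rho X$,
we obtain
\begin{align}
X&\le L^C\Bigl(W+e\sup_x\sum_i\frac\tau{\tau+d_i(x)}\Bigr),\label{eq:msup}\\
\osc_{B_{d(x)/2}(x)}m&\le L^Cd(x)\Bigl(W+\rho X+e\sum_i\frac\tau{d_i(x)^2}\Bigr)
\qquad\text{if }d(x)\ge8R\tau .\label{eq:mosc}
\end{align}
The $x_i$ are $\delta$-separated, so the sum in \eqref{eq:msup} is at most
$C(1+\tau\sqrt N/\delta)$. On $\partial B_{\delta/2}(x_i)$, the sum in
\eqref{eq:mosc} is at most $CL\tau/\delta^2$. Hence
\begin{equation}\label{eq:Xcrude}
X\le L^CW+e/\rho,\qquad\osc_{\partial B_{\delta/2}(x_i)}m\le W+e .
\end{equation}

\smallskip\noindent\textbf{Step 2: the local expansion.}
Apply the Green representation for $\Delta$ on $B_{\delta/2}(x_i)$ to
\eqref{eq:m} and \eqref{eq:w}. By \eqref{eq:Xcrude}, the harmonic parts have
gradient $O((W+e)/\delta)$ on $B_{\delta/4}(x_i)$. By \eqref{eq:sources},
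the potentials of $\dv Y_l+f_l$ are $O(e\sqrt{\tau/r})$. The bounded terms
contribute $O((1+X)\delta^2)$, which is smaller. The densities $\mathsf p_i$
and $\mathsf p_i'$ produce the two logarithms. This proves
\eqref{eq:expansion}. Evaluating at $x_i$ gives the bounds for $m_i$ and
$w_i$.

\smallskip\noindent\textbf{Step 3: the flux controls the neck.}
Put $e_*=\max_i|a_i|+\tau+\tau X+(W+e)\tau/\delta$. Let $R'>8R$ be a large
constant, and let $\cC'=\cC_{2R'}\setminus\cC_{R'}$. By
\eqref{eq:expansion} and Caccioppoli's inequality for the sheets,
\[
\tau\sup_{\cC'}|v_i|\le Ce+C_{R'}e_*,\qquad
\tau\|\nabla v_i\|_{L^2(\cC')}\le Ce/\sqrt{R'}+C_{R'}e_*,
\]
with $C$ independent of $R'$. Test the Euler--Lagrange equation with
$\dot t_i=0$ and $\dot v_i=\vartheta(|y|/R')v_i$. By
\eqref{eq:neckcoercive}, the terms quadratic in $v_i$ which come from $G_2$
and $\frac12|p|^2$ are at least $cZ^2$, minus a constant times the product
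of the two displayed quantities. Here
\[
Z^2=\tau^2\bigl(\|v_i\|_{H^1(\cC_{2R})}^2+\|\nabla v_i\|_{L^2(\cC_{R'})}^2\bigr).
\]
The truncated remainders are bounded, so all other terms are at most
$C_{R'}e_*(Z+e+e_*)$. Thus
$Z^2\le Ce^2/\sqrt{R'}+C_{R'}e_*(e+e_*)$. Maximizing over $i$ and fixing
$R'$ large gives $e\le Ce_*$. By \eqref{eq:Xcrude}, this means
\begin{equation}\label{eq:eflux}
e\le C\bigl(\max_i|a_i|+b\bigr).
\end{equation}

\smallskip\noindent\textbf{Step 4: the height controls the flux.}
Subtract the equations of the two sheets. Outside the balls
$B_{2\delta'}(x_l)$ we get
\begin{equation}\label{eq:linearw}
-\dv(\mathsf A\nabla w)=O(1+X)+\dv O(W),
\end{equation}
where $\mathsf A$ is symmetric and $\frac12\le\mathsf A\le2$, by
\eqref{eq:remainder}. On those balls $|w|\le C(L^{1/4}e+b)$, by
\eqref{eq:expansion}. Extend $\mathsf A$ to them by the identity and the
data by zero. The solution of \eqref{eq:linearw} on $B_\rho(x_i)$ with zero
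boundary values is $O(\rho^2(1+X)+\rho W)=O(e+b)$.

The $\mathsf A$-harmonic function on
$B_\rho(x_i)\setminus B_{2\delta'}(x_i)$ with inner value $0$ and outer
value $1$ is at most $C_0L^{-1}\log(d_i/\tau)$. This follows from Harnack's
inequality on circles and the comparison of capacities \cite{LSW63}. The
maximum principle on the perforated ball now gives
\begin{equation}\label{eq:barrier}
|w|\le C(L^{1/4}e+b)+C_0\,b\log^+(d_i/\tau)\qquad\text{on }B_\rho(x_i).
\end{equation}
Comparing this with \eqref{eq:expansion} at $d_i=\delta/L$, we find
$|a_i|\le C_0b+o(e+b)$. Together with \eqref{eq:eflux}, this proves
$e\le Cb$ and $|a_i|\le C_0b$.

By \eqref{eq:barrier}, $|w|=o(W)$ where $d\le2\delta$. Where
$d(x)\ge2\delta$, the H\"older estimate for \eqref{eq:linearw} on
$B_\delta(x)$ gives $w(x)-[w]_x=o(W)$. This proves \eqref{eq:Wmean}.
\end{proof}

The next lemma compares configurations that differ by one neck.

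\begin{lemma}[Forgetting a neck]\label{lem:forget}
Suppose the configuration remains admissible when the $i$-th neck is
deleted, and let $\cF^\circ$ be the functional of the smaller configuration.
Let $U^\circ$ be obtained from the minimizer $U$ by forgetting $(t_i,v_i)$.
Then
\[
|\cF^\circ(U^\circ)-\cE-\cB_i|\le Cb^2,
\]
and for every competitor $U^\circ+\varphi$ for $\cF^\circ$,
\[
\mathrm d\cF^\circ(U^\circ)\varphi\ge-4\pi a_i[\beta]_{x_i}
-4\pi a_i'\int\beta\,\mathsf p_i'-Cb\|\varphi\| .
\]
\end{lemma}

\begin{proof}
Apart from $\cB_i$, the two functionals differ in three ways. First, the
threshold $s$ decreases on the part of $B_\rho(x_i)$ where $x_i$ is the
nearest neck. There $\int(s^3+s^4)\le C\tau^2$, so by \eqref{eq:remainder}
the value changes by $O(\tau^2)$ and the differential by $O(\tau)$. Second,
the densities differ on $D_i$, where both energies are $O(e^2)$. Third,
$\Pi((1-\omega)m)$ changes by $O(\tau^2X)$. This proves the first estimate.

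For the second, extend $\varphi$ to the $i$-th neck by \eqref{eq:lift}. The
first variation of $\cF$ in this direction is nonnegative. By the definition
of $a_i$ and $a_i'$ and by \eqref{eq:sources}, it exceeds
$\mathrm d\cF^\circ(U^\circ)\varphi$ by
$4\pi a_i[\beta]_{x_i}+4\pi a_i'\int\beta\mathsf p_i'+O(e)\|\varphi\|$.
\end{proof}

\subsection{Optimal configurations}

Competitors can be transported continuously to nearby configurations, so
$\cE$ is upper semicontinuous. Hence $\cE-\mu N$ attains a maximum over all
admissible configurations, with any $N$, and all $\|\xi\|\le\eps$. We first
bound this maximum from below by a capacity computation familiar from
perforated domains \cite{CM97}.

\begin{lemma}\label{lem:value}
We have $\max(\cE-\mu N)\ge2|\Sigma|-2\eps\int|k_0|-o(\eps)$. At a maximum,
$N\le C/\tau$.
\end{lemma}

\begin{proof}
For any configuration, let $U_0$ be the competitor with $t_i=0$, $v_i=0$ and
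$\eta=0$, whose sheets are cut off to zero between $|y|=2R$ and $|y|=4R$.
Then
\begin{equation}\label{eq:U0}
\begin{aligned}
\cF(U_0)&=2|\Sigma|+O(N\tau^2L^{1/8}+\eps^2),\\
\mathrm d\cF(U_0)\varphi&=-2\int k_0\beta+O(\tau\sqrt N+\eps)\|\varphi\| .
\end{aligned}
\end{equation}
The first identity shows that the second assertion of the lemma follows from
the first.

Fix $c_1>0$. Partition $\Sigma$ into
$N=(1+o(1))(2\pi\tau)^{-1}\int(|k_0|+c_1)$ sets, each of mass at most
$2\pi\tau$ for the measure $(|k_0|+c_1)\dd A_\gamma$ and contained in a ball
$B_{C\rho}(x_i)$, with the $x_i$ separated by $2c\rho$. To do this, use
square grids in finitely many charts in which the measure is Lebesgue, and
$O(1/\rho)$ further sets along the boundaries of the charts. With
$\theta_i=1$ this configuration is admissible.

Let $U_0+\varphi$ be its minimizer, and let $\beta_i$ be the mean of $\beta$
on $\partial B_{c\rho}(x_i)$. The squares of the means of $\beta$ on the
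circles $\partial B_\delta(x_i)$ add up to at most $C\sqrt L\|\varphi\|^2$.
On $\{d\ge\delta\}$ we have $s=o(1)$. Radial integration and
\eqref{eq:convex} therefore give $2\pi\sum\beta_i^2\le(1+o(1))L\cD$. By the
Poincar\'e inequality,
\[
\Bigl|\int k_0\beta\Bigr|\le2\pi\tau\sum_i|\beta_i|+C\rho\|\varphi\|
\le(1+o(1))\sqrt{\mu N\cD}.
\]
So \eqref{eq:U0} gives $\cE\ge2|\Sigma|-(1+o(1))\mu N$. Since
$\mu N=(1+o(1))\eps\int(|k_0|+c_1)$ and $c_1$ is arbitrary, the lemma
follows.
\end{proof}

From now on we fix a maximizing configuration and parameter $\xi$, with
minimizer $U$.

\begin{proposition}\label{prop:optimal}
If the absolute constant $K$ is large enough, then:
\begin{enumerate}[label=(\roman*)]
\item $W<K\eps$, $e\le C\tau$ and $2/K<|a_i|/\tau<K/2$;
\item $\dist(x_i,x_l)>\delta$ for $i\ne l$, and every anchor ball has at
least two necks in its interior;
\item $\hat a_i=a_i+o(\tau)$ and $|\theta_i-\hat a_i/\tau|\le2\sigma_1$;
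\item each ball of radius $\rho$ contains at most $L^2$ necks, and
$X\le\tau L^C$.
\end{enumerate}
In particular, all nearby configurations are admissible.
\end{proposition}

\begin{proof}
We compare with configurations obtained by changing one neck, keeping $\xi$
fixed. Their minimizers and associated quantities carry a star. In each case
$\varphi$ is the difference of the two minimizers after forgetting the neck
in question, and $\cD$ refers to the configuration without that neck. By
\eqref{eq:Wmean} applied to $U^*$,
\begin{equation}\label{eq:bstar}
b^*\le C\bigl(b+\sqrt{\cD/L}\bigr).
\end{equation}

\smallskip\noindent\textbf{Step 1: inserting a neck.}
Let $d(x)\ge\delta$. Adding $(x,1)$ gives an admissible configuration, since
$N\le C/\tau$. Maximality and Lemma~\ref{lem:forget}, applied to $U^*$, give
\[
\mu\ge\cE^*-\cE\ge\cD-C(b^*)^2-\tau^2L^{1/8}.
\]
By \eqref{eq:bstar}, $\cD\le2\mu+Cb^2$. As $w^*$ vanishes on $B_\tau(x)$,
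\eqref{eq:point} gives
\[
[w]_x^2=[\beta]_x^2\le C_0\eps^2+CW^2/L .
\]
Now \eqref{eq:Wmean} yields $W\le C_0\eps$. By Lemma~\ref{lem:apriori},
$|a_i|\le C_0\tau$ and $e\le C\tau$. By \eqref{eq:Xcrude}, $X\le C\rho$.

Suppose an anchor ball had at most one neck in its interior. On this ball
$k_0$ has a fixed sign and $|k_0|\ge1/(2L)$. Testing \eqref{eq:w} with a
cutoff supported in the concentric ball of half the radius gives
$c\ell^2/L\le C\eps+o(\ell^2/L)$. This is false, because $\ell^2/L=\tau L^3$.
Hence any one neck may be deleted.

\smallskip\noindent\textbf{Step 2: deleting a neck.}
Delete the $i$-th neck. By maximality and Lemma~\ref{lem:forget},
\[
-\mu\ge\cE^*-\cE\ge\cD-4\pi|a_i|\,|[\beta]_{x_i}|-o(\tau)\sqrt{L\cD}-C\tau^2 .
\]
With \eqref{eq:point} this gives $\mu\le C_0La_i^2+o(\mu)$, so
$|a_i|\ge\tau/C_0$. We can now fix $K$ so that (i) holds.

Suppose another neck lay within distance $2\delta$ of $x_i$. Since $\beta$
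vanishes near that neck, we would have $[\beta]_{x_i}^2\le C\sqrt L\,\cD$.
The inequality above would then give $\mu=o(\mu)$. This proves (ii).

\smallskip\noindent\textbf{Step 3: resizing a neck.}
By \eqref{eq:expansion}, $\hat a_i=a_i+o(\tau)$. So we may replace
$\theta_i$ by $\hat a_i/\tau$. Both $w$ and $w^*$ vanish near $x_i$, hence
$[\beta]_{x_i}=0$ and $|\int\beta\mathsf p_i'|\le CL^{1/8}\|\varphi\|$.
Applying Lemma~\ref{lem:forget} to both minimizers and using
\eqref{eq:bstar}, we get
\[
0\ge\cE^*-\cE\ge\tfrac12\cD-C\tau^2+\cB_i-\cB_i^* .
\]
Thus $\cD\le C\tau^2L^{1/8}$, and so
$|\hat a_i^*-\hat a_i|\le C\tau L^{-1/16}$. It follows that $\cB_i^*=0$ and
then that $\cB_i\le C\tau^2$. If $|\theta_i-\hat a_i/\tau|$ were at least
$2\sigma_1$, we would have $\cB_i=\tau^2L^{1/8}$. This proves (iii).

\smallskip\noindent\textbf{Step 4: counting necks.}
Let $B_\rho(x)$ contain the largest possible number $n$ of necks. Test
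\eqref{eq:w} with $\zeta^2w$, where $\zeta$ cuts off $B_{2\rho}(x)$ in
$B_{4\rho}(x)$. By \eqref{eq:sources} and \eqref{eq:expansion},
\[
\int_{B_{2\rho}(x)}|\nabla w|^2\le C\eps^2+Cn\tau^2L^{1/8}.
\]
On the other hand, $w=0$ on $B_\tau(x_i)$ and $|w|\ge c\tau\sqrt L$ on
$\partial B_{\delta/L}(x_i)$. So each of the $n$ necks contributes at least
$c\tau^2\sqrt L$ to the left side. Hence $n\le CL^{3/2}$, and
\eqref{eq:msup} gives $X\le\tau L^C$.
\end{proof}

\subsection{Removing the truncation and the constraints}

\begin{lemma}\label{lem:inactive}
If $\sigma_1$ is small, the truncation is inactive at $U$.
\end{lemma}

\begin{proof}
The bounds on $m$ and $w$ in \eqref{eq:inactive} follow from
Proposition~\ref{prop:optimal}, and $|u_\pm|=o(s)$. Consider the oscillation
of $u_\pm$ on $B_{d(x)/2}(x)$. If $8R\tau\le d(x)\le\delta/L$, it is at most
$C\tau$ by \eqref{eq:expansion}. If $d(x)\ge\delta/L$, it is at most
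$C\tau L$, by \eqref{eq:mosc} and Proposition~\ref{prop:optimal}(i),(iv),
while $\log^3(d/\tau)\ge cL^{3/2}$. The interior gradient estimate gives
\[
|\nabla u_\pm|\le C\bigl(d^{-1}\osc u_\pm+s^2+d\bigr).
\]
Hence $|\nabla u_\pm|\le s/2$ wherever $d\ge R_2\tau$, for a constant
$R_2>8R$ independent of $\sigma_1$.

For the remaining region, choose one neck for each $j$ and pass to a
subsequence. Then $\theta_i\to\theta$, $a_i/\tau\to a$ with
$|a-\theta|\le2\sigma_1$, and $v_i\to v$ in $C^1_{\rm loc}(\theta\cC)$. The
local $C^{1,\beta_0}$ bounds for $v$, with some $\beta_0>0$, are independent
of $\sigma_1$. Let $\mathcal T(v)$ be the first variation at $v$ of the
limiting truncated frozen energy. It vanishes on compactly supported
functions orthogonal to $\cZ$.

The catenoid $a\cC$ is the graph over $\theta\cC$ of a function $v^a$, with
$v^a=(a-\theta)v_*+O(|a-\theta|^2)$ on compact sets. The truncation is
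inactive for $v^a$, so $\mathcal T(v^a)=0$. By \eqref{eq:expansion},
$v-v^a=\mathrm{const}+O(|y|^{-1/2})$ on each end. Caccioppoli's inequality
then gives $v-v^a\in\dot H$. Consequently $\mathcal T(v)-\mathcal T(v^a)$ is
a bounded functional on $\dot H$, and by density it vanishes on the
orthogonal complement of $\cZ$.

Since $\pair v\cZ=0$, the $\cZ$-component of $v-v^a$ is $O(|a-\theta|)$.
Test with the other component and use the convexity of the neck and sheet
densities, as in Lemma~\ref{lem:convex}. This gives
\begin{equation}\label{eq:vva}
\|v-v^a\|_{\dot H}\le C|a-\theta| .
\end{equation}
By interpolation, $v$ is as small as we wish in $C^1(\cC_{R_2})$ when
$\sigma_1$ is small. By our choice of $R$, this proves \eqref{eq:inactive}.
\end{proof}

In particular $U$ describes a smooth closed immersed surface $S$. We next
compute the force that the necks exert on the mean surface $m$.

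\begin{lemma}\label{lem:limit}
We have $\|\nabla m\|_{L^2}^2=o(\eps)$ and $\|\nabla w\|_{L^2}^2\le C\eps$.
The function $w/\eps-\sgn k_0$ tends to zero weakly$^*$ in $L^\infty$, and
$\eps^{-1}\nabla w\otimes\nabla w-\frac12|k_0|\gamma^{-1}$ tends to zero
weakly as a measure.
\end{lemma}

\begin{proof}
Put $L'=\log\bigl(\rho/(4RL\tau)\bigr)=(1+o(1))L$, and
\[
\phi_i=\min\Bigl\{1,\frac1{L'}\log^+\frac{d_i}{4R\tau}\Bigr\},\qquad
\phi=\frac{k_0}{(k_0^2+L^{-2})^{1/2}},\qquad
w_0=\eps\,\phi\min_i\phi_i .
\]
Then $\eps^2\int|\nabla\phi_i|^2=(1+o(1))\mu$, and the set
$\{\min_i\phi_i<1\}$ has measure $o(1)$. Let $\Omega_i$ be the Voronoi cell
of $x_i$, and let $U_1$ be obtained from the competitor $U_0$ of
Lemma~\ref{lem:value} by adding $w_0$ to $w$. Since $\int s^3\le C\tau$,
\[
\cF(U_1)\le2|\Sigma|+\eps^2\sum_i\int_{\Omega_i}|\nabla\phi_i|^2
-2\eps\int|k_0|+o(\eps).
\]
Combine this with $\cF(U_1)\ge\cE+c\|U_1-U\|^2$ and Lemma~\ref{lem:value}.
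We get
\[
\|U_1-U\|^2+\eps^2\sum_i\int_{\Sigma\setminus\Omega_i}|\nabla\phi_i|^2=o(\eps).
\]
This proves the two energy bounds. It also shows that
$\|\nabla(w-w_0)\|^2_{L^2}=o(\eps)$, and that $\nabla w\otimes\nabla w$
differs from $\eps^2\phi^2\sum_i\nabla\phi_i\otimes\nabla\phi_i$ by
$o(\eps)$ in $L^1$. Each $\phi_i$ is radial, and $\phi$ has oscillation
$o(1)$ on $\spt\nabla\phi_i$. So the trace-free part of
$\eps^{-1}\nabla w\otimes\nabla w$ tends weakly to zero.

For smooth $\zeta$, test \eqref{eq:w} with $\zeta w$ and with $\zeta w_0$.
Both functions vanish on $\spt\mathsf p_i$ and are $O(\tau L^{1/4})$ on
$\spt\mathsf p_i'$, and $\|Y_2\|_{L^2}^2\le C\tau$. Hence
\[
\int\zeta k_0w=\int\zeta|\nabla w|^2+o(\eps)
=\int\zeta k_0w_0+o(\eps)=\eps\int\zeta|k_0|+o(\eps).
\]
This identifies the trace. It also identifies the limit of $w/\eps$, since
this function is bounded and the limit of $k_0$ is nonzero almost
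everywhere.
\end{proof}

\begin{lemma}\label{lem:xi}
If $\kappa$ is small, then $\xi=o(\eps)$, $\xi=\Pi((1-\omega)m)$ and
$\eta\to0$.
\end{lemma}

\begin{proof}
On $\Sigma^*$ we have
$|Y_1|+|f_1|\le C\sum_\pm(u_\pm^2+|\nabla u_\pm|^2)$. Together with
\eqref{eq:sources} and Lemma~\ref{lem:limit}, this gives
$\|Y_1\|_{L^1}+\|f_1\|_{L^1}\le C\eps$. By \eqref{eq:m},
$\|m\|_{L^1}\le C\eps$ with $C$ independent of $\kappa$, and the functions
$m/\eps$ are precompact in $L^1$. Pass to a subsequence with
$m/\eps\to\bar m$, $\xi/\eps\to\bar\xi$ and $\eta\to\bar\eta$.

Minimality in $\eta$ gives $\|\eta\|\le C\kappa<1$. So $\eta$ is an interior
minimum, and
\[
\eta=\kappa\eps^{-2}\Pi_0(\varrho mw)+o(1),\qquad
\bar\eta=\pm\kappa\,\Pi_0(\varrho\bar m),
\]
where $\pm$ is the sign of $h$ on $\spt\varrho$.

Now vary $m$ by a smooth function $\zeta$, and expand $F$ to third order.
The disks $D_i$ and the fourth-order terms contribute $O(\tau)$. The other
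terms not displayed below are $o(\eps)$, by Lemma~\ref{lem:limit} and the
bound $X\le\tau L^C$. We obtain
\[
2\int\zeta\bigl(Jm+\Lambda(\Pi m-\xi)-\varrho\eta w\bigr)
+\Bigl\{2\int H_0\zeta-2\int k_1w\zeta+\int P_\zeta[\nabla w,\nabla w]\Bigr\}=o(\eps).
\]
By \eqref{eq:H0} and Lemma~\ref{lem:limit}, the expression in braces is
$o(\eps)$. This cancellation is the reason for our choice of $\Sigma_j$.
Therefore
\[
J_\infty\bar m-\kappa\varrho\,\Pi_0(\varrho\bar m)+\Lambda(\Pi\bar m-\bar\xi)=0 .
\]
For small $\kappa$, this says that $\bar m$ is the minimizer of the strictly
convex functional
\[
I(f)=\int fJ_\infty f-\kappa\|\Pi_0(\varrho f)\|^2+\Lambda\|\Pi f-\bar\xi\|^2,
\]
and testing with $\bar m$ gives
$I(\bar m)=\Lambda(\bar\xi-\Pi\bar m,\bar\xi)_{L^2}$.

The minimizer of $\cF$ depends continuously on $\xi$, so $\cE$ has gradient
$2\Lambda(\xi-\Pi((1-\omega)m))$ in $\xi$. Since $\xi$ maximizes $\cE$ over
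a ball, we get $I(\bar m)\ge0$. On the other hand, $I(\bar\xi)<0$ unless
$\bar\xi=0$, because nonzero Jacobi fields cannot vanish on
$\{\varrho>0\}$. Hence $\bar\xi=0$, and then $\bar m=0$ and $\bar\eta=0$.
Thus $\xi$ is an interior maximum, where the gradient vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
\textbf{Step 1: the constraints carry no multipliers.}
Let $S_r$ be any smooth variation of $S$. Moving a model neck in the
parameters $(x_i,t_i,\theta_i)$ generates the translation fields and $v_*$.
By Proposition~\ref{prop:spectrum}, their pairing with $\cZ$ is an
invertible $4\times4$ matrix. Since $v_i$ is small in $C^1$, the implicit
function theorem gives smooth curves $x_i(r),t_i(r),\theta_i(r)$ for which
the $i$-th neck of $S_r$ is the graph of a function orthogonal to $\cZ$.
These configurations are admissible for small $r$, by
Proposition~\ref{prop:optimal}.

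Keep $\eta$ fixed and let $U_r$ describe $S_r$. Take
$\xi(r)=\Pi((1-\omega)m)$ for these data, which is allowed by
Lemma~\ref{lem:xi}. The truncation remains inactive, so
\[
\cF_r(U_r)=\mathcal A_\eta(S_r)+\kappa^{-1}\eps^2\|\eta\|^2-\sum_i\cB_i(r).
\]
The Euler--Lagrange expression of $U_r$ depends smoothly on $r$ and vanishes
at $r=0$. Hence $\|\mathrm d\cF_r(U_r)\|=O(r)$ for fixed $j$. By
Lemma~\ref{lem:convex} and maximality,
\[
\cF_r(U_r)\le\cE_r+O(r^2)\le\cE+O(r^2)=\cF(U)+O(r^2).
\]
Consequently
\begin{equation}\label{eq:critical}
\frac{\mathrm d}{\mathrm dr}\Big|_{r=0}\Bigl(\mathcal A_\eta(S_r)-\sum_i\cB_i(r)\Bigr)=0 .
\end{equation}

\smallskip\noindent\textbf{Step 2: the terms $\cB_i$ vanish.}
Consider a sequence of necks as in the proof of Lemma~\ref{lem:inactive},
and suppose that $a\ne\theta$. Apply \eqref{eq:critical} to the variation
which changes $v_i$ by $\dot v=\vartheta(|y|/2R_0)v_*$. The derivative of
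$\tau^{-2}\mathcal A_\eta$ converges to $\mathcal T(v)\dot v$. This number
depends only on the $\cZ$-component of $\dot v$, which is that of $v_*$.

Write $o_1(1)$ for quantities that tend to zero with $\sigma_1$. We have
$|\nabla v|\le C/|y|$ on the ends, and $v=o_1(1)$ in $C^1$ on compact sets.
So by \eqref{eq:vva}, on $\dot H$,
\[
\mathcal T(v)-\mathcal T(v^a)=Q(v-v^a,\cdot)+o_1(1)|a-\theta| .
\]
Since $\pair v{v_0}=0$, Proposition~\ref{prop:spectrum} gives
\[
\mathcal T(v)\dot v=\bigl(\lambda_0\pair{v_*}{v_0}^2+o_1(1)\bigr)(a-\theta).
\]
Along the same variation $\theta_i'(0)=1+o_1(1)$ and $x_i'(0)=O(\tau)$. The
function $w$ is unchanged near $\spt\mathsf p_i'$, so
$\frac{\mathrm d}{\mathrm dr}\hat a_i=o(\tau)$. The other necks are not
affected. Hence the derivative of $-\cB_i$ is either zero or has the sign of
$\hat a_i/\tau-\theta_i$, which is that of $a-\theta$. For small $\sigma_1$
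this contradicts \eqref{eq:critical}.

Thus $\max_i|\theta_i-\hat a_i/\tau|\to0$, and all $\cB_i$ vanish near $U$.
By \eqref{eq:critical}, $S$ is an $h_\eta$-APMC surface. By \eqref{eq:vva},
the rescaled necks converge to their model catenoids.

Put $h_j=h_\eta$. Then $h_j\to h$ by Lemma~\ref{lem:xi}, and $h_j=h$ if
$E_0=0$. The surface is connected, and $\chi(S)=2\chi(\Sigma)-2N$ with
$N\to\infty$. Its curvature at the necks is at least $c/\tau$. The necks
have total area $O(\tau)$, and $s\to0$ in measure. This proves (i) and
(iii).

\smallskip\noindent\textbf{Step 3: self-intersections.}
Where $d\ge8R\tau$, Schauder estimates give $|\nabla^2u_\pm|\le Cs/d$. Hence
\[
|\Delta w+k_0|\le Cs^2/d+o(1)\le C\tau^{3/2}(\min\nolimits_id_i)^{-5/2}+o(1).
\]
Fix $c_1>0$ and a point $x_0$ with $k_0(x_0)\ge c_1$. For a large constant
$C$, the function
\[
w+\frac{c_1}8\dist(\cdot,x_0)^2-C\tau\max_i\sqrt{\tau/d_i}
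\]
is superharmonic on $B_{\rho L}(x_0)\cap\{d\ge8R\tau\}$. On
$\partial B_{\rho L}(x_0)$ it is at least $c\tau L^2$. On the circles
$d_i=8R\tau$ it is at least $-C\tau$. Therefore $w(x_0)\ge-C\tau$.

By \eqref{eq:expansion}, a neck with $a_i<0$ has $w\le-c\tau\sqrt L$ at
distance $\delta/L$. As $c_1$ is arbitrary, all necks near $x_0$ have
$a_i>0$. Then $w\ge\tau(K^{-1}\log R_3-C)$ on their circles of radius
$R_3\tau$, for any fixed $R_3$. Take $R_3$ large and repeat the argument
outside these circles. It gives $w(x_0)>0$ whenever $d(x_0)\ge R_3\tau$.
Inside the circles, $S$ is $C^1$-close to an embedded catenoid. So $S$ is
embedded over $\{k_0\ge c_1\}$. In the same way $w<0$ and $S$ is embedded
over $\{k_0\le-c_1\}$.

If $h>0$ on $\Sigma_\infty$, then $S$ bounds the region between the sheets.
If $h<0$ there, it bounds the complement of that region. In both cases its
normal points outward. This proves (ii).
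\end{proof}

We can now prove the results stated in the introduction. Note first that
$\max|A_S|$ is determined by the image of a closed immersed surface $S$.
Indeed, near the images of a dense set of points of $S$, the image is a
smooth embedded surface. So a sequence of surfaces with unbounded curvature
has infinitely many distinct images.

\begin{proof}[Proof of Theorem~\ref{thm:nondeg}]
The implicit function theorem gives $(\Phi-\eps_j\psi_j)$-minimal surfaces
converging smoothly to $\Sigma$. Theorem~\ref{thm:doubling} then applies
with $h_j=h$. It covers $\Phi$-good functions by Lemma~\ref{lem:null}.

Having a nondegenerate closed embedded minimal surface is an open condition
on the integrand and on the metric. To see that it is dense, take any closed
connected embedded $\Phi$-minimal surface $\Sigma$, which exists by
\cite[Theorem~A]{DDL24}. Multiply $\Phi$, or $g$ when $\Phi\equiv1$, by a
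positive function equal to $1+t\dist(\cdot,\Sigma)^2$ near $\Sigma$. The
surface stays minimal, and its Jacobi operator changes by $t$ times a
positive potential. So it is nondegenerate for small $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $h$ be $\Phi$-good and lie in the residual set of
Proposition~\ref{prop:generic}. The surface of Theorem~\ref{thm:JZa} has
dense simple points, so it is embedded and nondegenerate. Hence the
functions admitting a nondegenerate embedded APMC boundary are dense. They
form an open set by the implicit function theorem.

(ii) Let $A_0$ exceed twice the area bound of Lemma~\ref{lem:base}. Let
$\mathcal U_n$ be the set of $\Phi$-good functions $h$ admitting a
nondegenerate closed connected immersed $h$-APMC surface $S$ with
\[
\cH^2_g(S)<A_0,\qquad\chi(S)<-n,\qquad\max|A_S|>n,
\]
such that $|h|<1/n$ at all self-intersections of $S$, and such that $S$ is
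an embedded boundary with its outward normal if $h$ has no zeros. Having
zeros is a locally constant property among $\Phi$-good functions. So
$\mathcal U_n$ is open, by the implicit function theorem.

To prove density, let $h$ be $\Phi$-good. Lemma~\ref{lem:base}, applied to
$\Phi-\eps_j\psi_j$, and Lemma~\ref{lem:null} verify the hypotheses of
Theorem~\ref{thm:doubling}. For large $j$, the pair $(h_j,S_j)$ has all the
required properties except possibly nondegeneracy. Choose a simple point of
$S_j$. Add to $h_j$ the function $t\zeta d_S$, where $d_S$ is the signed
distance to $S_j$ and $\zeta\ge0$ is a bump function supported near that
point. Then $S_j$ remains a solution, and its second variation changes by
$-t\int\zeta u^2$. By unique continuation and connectedness, the form
$\int\zeta u^2$ is positive definite on the Jacobi fields. Hence $S_j$ is
nondegenerate for small $t\ne0$, and $h$ lies in the closure of
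$\mathcal U_n$.

Thus each $\mathcal U_n$ is open and dense, and every
$h\in\bigcap_n\mathcal U_n$ has the asserted surfaces.
\end{proof}

\appendix
\section{Construction and spectrum of the catenoid}\label{app:catenoid}

Let $\phi$ be a constant even elliptic integrand on $\R^2\times\R$ with
$\phi(-p,1)=1+\frac12|p|^2+O(|p|^3)$. Put $A=D^2\phi|_{\nu^\perp}$ on
$\mathbb S^2$, and
\[
\mathcal Lf=\tr\bigl(\cof A\,(\nabla^2f+fI)\bigr)
=\dv(\cof A\,\nabla f)+(\tr A)f .
\]
We use the theorem of Hilbert underlying his proof of the Brunn--Minkowski
inequality: \emph{the self-adjoint operator $-\mathcal L$ has exactly one
negative eigenvalue, and its kernel consists of the linear functions}; see
\cite[Sections~1.3 and~5]{KM17}. The transfer of the second variation to the
sphere by the Gauss map is also used in \cite{Ino24}.

\begin{proof}[Proof of Proposition~\ref{prop:catenoid}]
By Hilbert's theorem there is a unique even solution $f$ of
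\begin{equation}\label{eq:support}
-\mathcal Lf=2\pi(\delta_{e_3}+\delta_{-e_3}).
\end{equation}
Since $A(\pm e_3)=I$, we have $f=-\log r+\mathrm{const}+O(r^{1/2})$ at
distance $r$ from either pole, with the corresponding estimates for
derivatives. Define the odd map $\Psi=\nabla f+f\nu$ on
$\mathbb S^2\setminus\{\pm e_3\}$. Its differential is
$B=\nabla^2f+fI$. For $\nu$ proportional to $(-p,1)$ with $p$ small,
\[
\Psi=\Bigl(\frac p{|p|^2}+O(|p|^{-1/2}),\ -\log|p|+\mathrm{const}+O(|p|^{1/2})\Bigr).
\]
This gives the asserted ends.

The equation $\tr(\cof A\,B)=0$ shows that $B$ is indefinite wherever it is
nonzero. Its positive eigenlines then form a line field, which has index $1$
at each pole. At a zero of $B$, subtract from $f$ the linear function that
agrees with it to second order. The difference vanishes to a finite order
$n\ge3$, and its leading term is a harmonic polynomial for the frozen
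operator \cite{HW53}. So the zero is isolated and has index $1-n/2<0$. The
indices add up to $2$, hence $B$ has no zeros. Thus $\Psi$ is an immersion
with Gauss map $\nu$ and shape operator $B^{-1}$. It is $\phi$-minimal,
since $\tr(AB^{-1})=\tr(\cof A\,B)/\det B=0$.

To prove embeddedness, consider the integrands $(1-t)|\cdot|+t\phi$. For
$t=0$ we get the usual catenoid. The set of $t$ for which $\Psi$ is an
embedding is open, because the expansions of the ends are uniform. At a
limit of such parameters, a self-intersection must be tangential. It
therefore has the form $\Psi(\nu)=\Psi(-\nu)=-\Psi(\nu)$, and lies at the
origin. There the two sheets are graphs of $u(y)$ and $-u(-y)$ over their
common tangent plane, where $D^2u(0)$ is indefinite. Their difference
changes sign. This persists under perturbation, which is a contradiction.
Smooth dependence on $\phi$ follows from the uniqueness in
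\eqref{eq:support}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectrum}]
Let $\mathsf S$ be the shape operator of $\theta\cC$, and let
$u=v\,\mathbf n\cdot\nu$. For compactly supported $v$,
\[
Q(v)=\int_{\theta\cC}\bigl(A[\nabla u,\nabla u]-\tr(A\mathsf S^2)u^2\bigr).
\]
From $\tr(A\mathsf S)=0$ we get
$\mathsf SA\mathsf S=|\det\mathsf S|\cof A$. Pulling back by the Gauss map
gives $Q(v)=-\int_{\mathbb S^2}u\,\mathcal Lu$. The Gauss map is
quasiconformal and points have zero capacity. So $v\mapsto u$ identifies
$\dot H$ with $H^1(\mathbb S^2)$, and compactly supported functions are
dense. By Hilbert's theorem $Q$ has index one, and its kernel consists of
the translation fields.

The zeroth-order terms of $Q$ are supported in $\cC_{R_0}$, so $Q$ plus a
large multiple of $\pair\cdot\cdot$ is coercive. Hence $Q$ has a first
eigenfunction $v_0>0$ with respect to $\pair\cdot\cdot$, with negative
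eigenvalue $-\lambda_0$. Moreover, $Q$ is positive definite on the
orthogonal complement of $\cZ$.

Suppose there were radii $R_n\to\infty$ and functions $v_n$ orthogonal to
$\cZ$ with $\pair{v_n}{v_n}=1$ and $Q_{R_n}(v_n)\le1/n$. The density of $Q$
is nonnegative on the ends. So a subsequence converges weakly on compact
sets to some $v\in\dot H$ orthogonal to $\cZ$, with $\pair vv=1$ and
$Q(v)\le0$. This is impossible. The argument allows $x$ and $\theta$ to vary
in their compact ranges. Thus $Q_R(v)\ge c\pair vv$ for large $R$, and
G\aa rding's inequality gives \eqref{eq:neckcoercive}.

Finally, the normal component of the dilation field is the support function
$f$. The function $u_0=v_0\,\mathbf n\cdot\nu$ is smooth and positive on
$\mathbb S^2$. Testing \eqref{eq:support} with $u_0$ gives
\[
-\lambda_0\pair{v_*}{v_0}=2\pi\bigl(u_0(e_3)+u_0(-e_3)\bigr)>0 .\qedhere
\]
\end{proof}

\end{document}
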